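\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\K{\mathcal{K}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\lb{\mathcal{L}}
\def\one{\mathbf{1}}
\def\db{\bar\partial}
\def\rmax{\operatorname{rmax}}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem*{Th*}{Theorem}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{example}{Example}
\newtheorem{DEFIN}{Definition}

\begin{document}
\title{Gromov widths of powers, rational curves and Biran's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety with a K\"ahler form. We prove that the Gromov width of the Cartesian power $X^N$ converges, as $N\to\infty$, to the least area of a rational curve through a very general point of $X$. Thus $X$ is uniruled if and only if the widths of its powers are bounded. If the form is integral, the limit is at least $1$, the bound conjectured by Biran, and his conjecture holds for all high powers of $X$ unless $X$ is covered by lines. The lower bound is valid for every compact K\"ahler manifold. In the first part we twist the complex structure of $X\times(\P^n)^k$ by non-closed $(0,1)$-forms, and show that the positive currents which obstruct balls for every twist come from rational curves. In the second part we realize these twists inside $X^N$, using small Darboux charts of the factors in place of the projective spaces. In general the resulting balls are larger than any that come from simplices in Newton--Okounkov bodies.
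\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Gromov's proof of the non-squeezing theorem \cite{Gr} shows that holomorphic spheres of small area prevent the symplectic embedding of large balls. The converse problem is to produce large balls from the mere absence of such spheres. In this paper we solve it, with the sharp constant, for the high powers of an arbitrary projective manifold.

All manifolds are connected and all varieties are complex. Products carry the product symplectic form.

\begin{DEFIN}
The \textbf{Gromov width} $w_G(M)$ of a symplectic manifold of dimension $2n$ is the supremum of the capacities $c$ for which the ball $\{z\in\C^n:\pi|z|^2<c\}$ embeds symplectically in $M$.
\end{DEFIN}

Biran's conjecture predicts that $w_G(M)\ge1$ whenever $M$ is closed and its symplectic class is integral (see \cite{KT,Ka}). Harada and Kaveh \cite{HK} proposed the projective case as an application of their integrable systems. Two known sources of balls form the background to our result.

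\begin{example}\label{ex-NO}
Let $\lb$ be an ample line bundle on a projective $n$-fold $X$. Developing the method of \cite{HK}, Kaveh \cite{Ka} and Witt Nystr\"om \cite{WN} obtained balls in $X$ from simplices in a Newton--Okounkov body of $\lb$. This gives $w_G(X)\ge 1$ if $\lb$ is very ample. Such simplices also bound from below the Seshadri constant of $\lb$ at a very general point \cite{Ito}, and that constant is at most $w_G(X)$ \cite{MP}. It is at least $1$ on surfaces \cite{EL}, and at least $1/n$ in general \cite{EKL}.
\end{example}

\begin{example}\label{ex-flux}
If $\Sigma$ is a closed surface of positive genus, then $\Sigma\times\C$ contains balls of every capacity. This goes back to Polterovich and Lalonde \cite{La}, and it underlies Guth's embeddings of polydiscs \cite{Gu}. The first cohomology of $\Sigma$ is used to pull apart the sheets of an immersed ball, and the large factor $\C$ provides the room to do so.
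\end{example}

The power $X^N$ has no large factor, it may be simply connected, and its Seshadri constant does not grow with $N$. Nevertheless its width approaches the following number.

\begin{DEFIN}
Let $(X,\omega)$ be a compact K\"ahler manifold. For $p\in X$ put
\[
\rho(p)=\inf\Big\{\int_C\omega\ :\ C\subset X\text{ an irreducible rational curve through }p\Big\},
\]
with $\inf\emptyset=\infty$. We write $\rho(X)=\sup_p\rho(p)$.
\end{DEFIN}

Our main result is the lower bound below (Section \ref{sec-transfer}).

\begin{Th*}[A]
Let $(X,\omega)$ be a compact K\"ahler manifold and let $0<c<\rho(X)$. Then $w_G(X^N)\ge c$ for all sufficiently large $N$.
\end{Th*}

For projective $X$ the reverse inequality follows from Gromov's argument and the theorem of Koll\'ar and Ruan (see \cite{BCF}). Together they give the following (Section \ref{sec-proj}).

\begin{Th*}[B]
Let $X$ be a smooth projective variety with a K\"ahler form $\omega$.
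\begin{itemize}
\item[(1)] We have $\lim_{N\to\infty}w_G(X^N)=\rho(X)$. This is the least area of a rational curve through a very general point of $X$.
\item[(2)] The variety $X$ is uniruled if and only if the numbers $w_G(X^N)$ are bounded.
\item[(3)] If $[\omega]$ is integral, the limit is a positive integer or $\infty$. Unless $X$ is covered by rational curves of area $1$, we have $w_G(X^N)>1$ for all large $N$.
\end{itemize}
\end{Th*}

Two comments on the scope of these statements are in order.
\begin{itemize}
\item[(i)] Nothing is assumed about sections of line bundles, toric degenerations or the topology of $X$. For instance, powers of a fixed K3 surface or quintic threefold contain arbitrarily large balls.
\item[(ii)] We do not prove Biran's conjecture for $X$ itself. Our argument also gives no bound on $N$.
\end{itemize}

Several questions remain. When $X$ is not uniruled, volume allows $w_G(X^N)$ to grow linearly in $N$, and we do not know the true rate. One would also like to treat closed symplectic manifolds that are not K\"ahler.

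Here is an outline of the proof. To embed a ball it suffices to find an almost complex structure, and a form taming it with a logarithmic pole of the right weight. Taming forms were used in a similar way, for integrable structures, in \cite{LMS,EV}. By Sullivan's duality \cite{Su}, the obstructions are closed positive currents with a large Lelong number.

In Part 1 we adjoin to $X$ new coordinates $w$ subject to equations $\db w=\alpha$. Over a curve of positive genus this is the familiar way to remove a compact curve by passing to an affine bundle (compare \cite{BdO}). The difficulty lies in currents which are not carried by curves. We write the local coordinates at $p$ as a sum of many functions $w_q$, each holomorphic outside a tiny ball, much as in Vitushkin's localization \cite{Vi}. This forces an extreme obstructing current to have large Lelong numbers at infinitely many points. Siu's theorem then produces a curve, which must be rational.

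In Part 2 the factors of $X^N$ supply the new coordinates for one another. There are too few factors for each to have its own supply, so they are shared according to a family of sets with small intersections, as in the designs of Nisan and Wigderson \cite{NW}. Averaging over each set makes the demand on any one factor small.

\part{Twisted products and rational curves}

\section{Preliminaries for Part 1}\label{sec-prelim1}

Let $(M,J)$ be an almost complex manifold. For real $2$-forms we write $\Theta\ge\Theta'$ if $\Theta(v,Jv)\ge\Theta'(v,Jv)$ for all $v$. A \emph{metric} is a $2$-form $g$ with $g(v,Jv)>0$ for $v\neq0$. A closed metric is thus a symplectic form taming $J$. For a possibly vector-valued $1$-form $\gamma$, we let $|\gamma|^2$ denote the $(1,1)$-form with value $|\gamma(v)|^2+|\gamma(Jv)|^2$ on $(v,Jv)$. We put $d^cu=-\frac1{4\pi}du\circ J$, so that $dd^c\log|z|^2$ is the unit Dirac mass on $\C$.

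A \emph{positive current} is a functional $T(\Theta)=\int\Theta(v,Jv)\,dm(v)$, where $m$ is a finite positive measure on the unit tangent bundle. It can be evaluated on bounded Borel forms. It is \emph{closed} if it vanishes on $d\gamma$ for all compactly supported smooth $\gamma$. Holomorphic maps of compact manifolds push closed positive currents forward to closed positive currents.

Suppose that $T$ is closed and positive, and that $J$ is integrable near $x$, with holomorphic coordinates $y$ centered at $x$. The quantity
\[
\nu(T,x,r)=r^{-2}\,T(\one_{B(x,r)}\,dd^c|y|^2)
\]
is non-decreasing in $r$. Its limit as $r\to0$ is the \emph{Lelong number} $\nu(T,x)$, which is additive and upper semicontinuous in $T$. We refer to \cite[Chapter III]{De} for these facts, and we use the following standard results.

\begin{itemize}
\item[(a)] (Sullivan's Hahn--Banach argument \cite{Su}.) Let $M$ be compact and let $\Theta$ be a smooth $2$-form with $T(\Theta)>0$ for every closed positive $T\ne0$. Then $\Theta+d\beta$ is a metric for some smooth $\beta$.
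\item[(b)] (Siu \cite{Siu}.) On a complex manifold, $\{x:\nu(T,x)\ge t\}$ is analytic of dimension at most $1$ for every $t>0$. If it contains an irreducible curve $C$, then $\one_CT=\mu[C]$ with $\mu\ge t$.
\item[(c)] (Skoda--El Mir \cite[III.2]{De}.) On a complex manifold, $\one_ZT$ is closed for every analytic subset $Z$.
\item[(d)] (\cite[Lemma 2.1]{DP}.) If $Z$ is a proper analytic subset of a compact K\"ahler manifold $(X,\omega)$, there is a smooth function $\psi_Z$ on $X\setminus Z$ which tends to $-\infty$ at $Z$ and satisfies $dd^c\psi_Z\ge-\mathrm{const}\cdot\omega$.
\end{itemize}

We write $\rmax(t_1,\dots,t_m)$ for the regularized maximum \cite[I.5.18]{De}. It is the convolution of $\max$ with a product of even mollifiers supported in $[-1,1]$. It is smooth, convex and non-decreasing, and it lies between $\max$ and $\max+1$. Its first derivatives sum to $1$, and its second derivatives are bounded in terms of $m$. A variable that is at least $2$ below the maximum can be deleted, and $\rmax(t)=t$.

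For $r>0$ put $\ell_r(y)=\rmax(\log|y|^2,\log r^2-2)$. This is a smooth plurisubharmonic function. It equals $\log|y|^2$ for $|y|\ge r$ and lies between $\log r^2-2$ and $\log r^2$ for $|y|\le r$. Scaling and the Lelong--Jensen formula give
\begin{equation}\label{eq-ell}
dd^c\ell_r\le \mathrm{const}\cdot r^{-2}dd^c|y|^2,\qquad
T(\one_{B(x,r')}\,dd^c\ell_r)=\nu(T,x,r')\quad(r'>r).
\end{equation}

We say that a function $u$ has a \emph{pole of weight $c$} at $o$ if $J$ is integrable near $o$ and $u\le c\log|y|^2+O(1)$ there. The next lemma is a form of Demailly's comparison theorem.

\begin{Lem}\label{lem-pole}
Let $u$ be smooth on $M\setminus\{o\}$, with a pole of weight $1$ at $o$ and with $dd^cu\ge-\mathrm{const}\cdot g$ near $o$. Let $T$ be closed and positive. Assume that $T(dd^cu')=0$ for every smooth $u'$ which equals $u$ outside a small ball about $o$; this is automatic if $M$ is compact. Then
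\[
\nu(T,o)+T(\one_{M\setminus\{o\}}dd^cu)\le0 .
\]
\end{Lem}

\begin{proof}
Fix $0<a<1$. On a small ball about $o$, replace $u$ by $u'=\rmax(u,a\ell_s-L)$. For $L$ large, $u'=u$ outside a ball $B_L$ which shrinks to $o$ as $L\to\infty$. Also $u'=a\ell_s-L$ on a smaller ball. Both balls can be chosen independently of the small number $s$. Between them we have $dd^cu'\ge-\mathrm{const}\cdot g$. Taking $s$ small and using \eqref{eq-ell}, we get
\[
0\ge T(\one_{M\setminus B_L}dd^cu)-\mathrm{const}\cdot T(\one_{B_L\setminus\{o\}}\,g)+a\,\nu(T,o).
\]
Now let $L\to\infty$ and $a\to1$.
\end{proof}

\section{Gluing taming forms}

Taming forms in one cohomology class need not differ by $dd^c$ of a function, so we work with pairs.

\begin{Def}
A \emph{potential} on $M$ is a pair $\varphi=(u,\beta)$. Here $u:M\to[-\infty,\infty)$ is continuous and is smooth on $\{u>-\infty\}$, and $\beta$ is a bounded smooth real $1$-form on that set. We put $D\varphi=dd^cu+d\beta$. Inequalities involving $D\varphi$ are understood to hold where $u$ is finite.
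\end{Def}

Given potentials $(u_i,\beta_i)$, $1\le i\le m$, and a number $\Lambda>0$, set
\[
u=\Lambda\,\rmax(u_1/\Lambda,\dots,u_m/\Lambda),\qquad \tau_i=\partial u/\partial u_i,\qquad \beta=\textstyle\sum_i\tau_i\beta_i .
\]
We call $(u,\beta)$ their \emph{$\Lambda$-gluing}. The weights $\tau_i$ are non-negative and sum to $1$. We call the index $i$ \emph{active} at a point if $u_i\ge\max_ju_j-2\Lambda>-\infty$ there. Near a point where $u$ is finite, the inactive indices can be deleted.

\begin{Lem}\label{lem-glue}
\begin{itemize}
\item[(a)] There is $\kappa>0$, depending only on $m$, such that
\[
dd^cu\ge\textstyle\sum_i\tau_i\,dd^cu_i+\kappa\Lambda\sum_i|d\tau_i|^2 .
\]
\item[(b)] Suppose $|\beta_i|^2\le bg$ for all $i$, and $\Theta+D(u_i,\beta_i)\ge\delta g$ wherever $i$ is active, with $\delta>0$. If $\Lambda$ is large in terms of $m$, $b$ and $\delta$ only, then $\Theta+D(u,\beta)\ge\frac\delta2 g$.
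\end{itemize}
\end{Lem}

\begin{proof}
Let $H$ be the Hessian of $u$ in the variables $u_i$. Put $a=(du_i(v))_i$ and $a'=(du_i(Jv))_i$. By the chain rule, the value of $dd^cu-\sum\tau_idd^cu_i$ on $(v,Jv)$ is $\frac1{4\pi}(\langle Ha,a\rangle+\langle Ha',a'\rangle)$. Since $0\le H\le \mathrm{const}/\Lambda$, we have $|Ha|^2\le(\mathrm{const}/\Lambda)\langle Ha,a\rangle$. As $Ha=(d\tau_i(v))_i$, this proves (a). For (b), note that $d\beta=\sum\tau_id\beta_i+\sum d\tau_i\wedge\beta_i$ and that
\[
d\tau_i\wedge\beta_i\ge-\kappa\Lambda|d\tau_i|^2-|\beta_i|^2/(4\kappa\Lambda).\qedhere
\]
\end{proof}

\begin{Prop}\label{prop-ball}
Let $(M,\omega)$ be a closed symplectic manifold and let $\omega$ tame $J$. Suppose that $\varphi=(u,\beta)$ is a potential, finite away from one point $o$, with a pole of weight $c$ at $o$. If $\omega+D\varphi\ge\delta\omega$ for some $\delta>0$, then $w_G(M,\omega)\ge c$.
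\end{Prop}

\begin{proof}
Fix $0<c'<c$ and a small coordinate ball about $o$. On it, choose a bounded $\beta_0$ with $d\beta_0=-\omega$, and let $u_0=c'\ell_s+|y|^2-L$. Then $\omega+D(u_0,\beta_0)=dd^cu_0\ge dd^c|y|^2$. So Lemma \ref{lem-glue}(b) applies to $\varphi$ and $(u_0,\beta_0)$, with $\Lambda$ independent of $s$ and $L$.

Choose $L$ so large that $u_0$ is inactive near the boundary of the ball. Since $c'<c$, the function $u$ is inactive on some ball $B(o,r)$ independent of $s$. Take $s<r$. We obtain a smooth form $\omega'$ on $M$ which is cohomologous to $\omega$, tames $J$, and equals $dd^cu_0$ on $B(o,r)$.

Write $u_0=f(\log|y|^2)$. The map $y\mapsto (f'(\log|y|^2)/\pi)^{1/2}\,y/|y|$ identifies $(B(o,r),\omega')$ with the standard ball of capacity $c'+r^2$. All forms on the segment from $\omega$ to $\omega'$ tame $J$. By Moser's theorem, $(M,\omega')$ is symplectomorphic to $(M,\omega)$.
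\end{proof}

\section{Twisted products}\label{sec-twist}

For the rest of Part 1 we fix a compact K\"ahler manifold $(X,\omega)$ of dimension $n$ and a point $p$. We also fix holomorphic coordinates $z$ centered at $p$ and defined for $|z|<1$.

\begin{Def}
Let $(\alpha_l)_{l\in F}$ be a finite family of smooth $\C^n$-valued $(0,1)$-forms on $X$, each vanishing near $p$. On $E_F=X\times(\C^n)^F$, with fiber coordinates $w_l$, define
\[
J\big(v,(\xi_l)\big)=\big(J_Xv,\ (i\xi_l-2i\alpha_l(v))\big).
\]
Translations of $\C^n$ extend to $\P^n$, fixing the hyperplane at infinity. Hence $J$ extends smoothly to $Y_F=X\times(\P^n)^F$. We call $(Y_F,J)$ the \emph{twisted product}, and we write $o=(p,0)$.
\end{Def}

The definition says that $\db w_l=\alpha_l$. The projections $Y_{F'}\to Y_F$, for $F\subset F'$, are holomorphic. Near $\{p\}\times(\P^n)^F$ the structure $J$ is the product structure.

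For $W>0$, let $\sigma_l^W$ be the pull-back from the $l$-th factor of the Fubini--Study form $dd^c\log(W^2+|w|^2)$. Let $|\cdot|_W$ be the corresponding norm on $\P^n$. We write $\sigma_l=\sigma_l^1$ and $\sigma=\sum_l\sigma_l$. For $V=(v,(\xi_l))$, a direct computation gives
\begin{equation}\label{eq-sigma}
\sigma_l^W(V,JV)=|\xi_l-\alpha_l(v)|_W^2-|\alpha_l(v)|_W^2,\qquad |\alpha_l(v)|^2_W\le|\alpha_l(v)|^2/(\pi W^2).
\end{equation}
Thus $\omega+\sum\sigma_l^W$ is a metric for large $W$. Since $\sigma_l^W$ is cohomologous to $\sigma_l$, letting $W\to\infty$ also shows that
\begin{equation}\label{eq-nonneg}
T(\sigma_l)\ge0\quad\text{for every closed positive current $T$ on $Y_F$.}
\end{equation}
Let $\K_F$ be the set of closed positive currents on $Y_F$ with $T(\omega)=1$ and $T(\sigma)=0$. It is convex and weakly compact.

On $E_F$ we measure lengths with the product of the K\"ahler metric and the Euclidean metric.

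\begin{Lem}\label{lem-stokes}
Let $T\in\K_F$. Then $T(\one_{\{w_l\in\C^n\}}|dw_l|^2)<\infty$ for each $l$. If $T$ is carried by $E_F$, then:
\begin{itemize}
\item[(a)] $T(d\gamma)=0$ for each smooth $1$-form $\gamma$ on $E_F$ of size $O(1+|w|)$ with $d\gamma$ bounded;
\item[(b)] $T(|\partial G|^2)=T(|\db G|^2)$ for each smooth $G:E_F\to\C^n$ with $dG$ bounded.
\end{itemize}
\end{Lem}

\begin{proof}
Multiply the identity $T(\sigma_l^W)=0$ by $W^2$ and let $W\to\infty$. By \eqref{eq-sigma} and Fatou's lemma, $T(\one_{\{w_l\in\C^n\}}|\partial w_l|^2)\le T(|\alpha_l|^2)$. This gives the first claim, so $T$ has finite mass on $E_F$.

For (a), cut $\gamma$ off between $|w|=W$ and $|w|=2W$. The error is at most a constant times the mass of $T$ on $\{|w|\ge W\}$, which tends to $0$. For (b), apply (a) to $\gamma=\operatorname{Im}\sum_j\bar G_j\,dG_j$.
\end{proof}

We shall use the following function twice. Let $y=(z,w)$ be the coordinates at $o\in Y_F$, and let $r$ be small. Put $\psi_r=\log|y|^2-\ell_r$, extended by $0$ outside $B(o,r)$. Let $\theta_r$ be $dd^c\ell_r$ times a cut-off function which is $1$ on $B(o,r)$ and is supported in $B(o,2r)$. Then
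\begin{equation}\label{eq-theta}
dd^c\psi_r\ge-\theta_r,\qquad T(\theta_r)\le\nu(T,o,2r).
\end{equation}

\begin{Lem}\label{lem-mono}
Let $F\subset F'$ and $T\in\K_{F'}$. Its push-forward $T_F$ lies in $\K_F$, and $\nu(T,o)\le\nu(T_F,o)$.
\end{Lem}

\begin{proof}
The first claim is clear. For the second we may assume $F'=F\cup\{l\}$. On $Y_{F'}=Y_F\times\P^n$ consider
\[
u=\rmax\Big(\psi_r,\ \log\frac{|w_l|^2}{1+|w_l|^2}-2\Big).
\]
It vanishes outside $B(o,r)\times\P^n$, and $J$ is the product structure near this set. It has a pole of weight $1$ at $o$. Lemma \ref{lem-pole} gives
\[
\nu(T,o)\le\nu(T_F,o,2r)+T(\one_{B(o,2r)\times\P^n}\,\sigma_l).
\]
As $r\to0$, the last term tends to $T'(\sigma_l)$, where $T'=\one_{\{o\}\times\P^n}T$. Both $T'$ and $T-T'$ are positive, and they are closed by the Skoda--El Mir theorem. Since $T(\sigma_l)=0$, inequality \eqref{eq-nonneg} forces $T'(\sigma_l)=0$.
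\end{proof}

\section{Currents which survive every twist}\label{sec-extreme}

We now fix a countable family $(\alpha_l)$ of forms as in Section \ref{sec-twist}, containing the following two collections.

\begin{itemize}
\item[(I)] For each $j$, a $C^0$-dense subset of the forms that vanish on $B(p,2^{-j})$.
\item[(II)] For each $s=2^{-j}$ with $j\ge2$, choose a smooth map $h_s:X\to\C^n$ equal to $z$ for $|z|\le s$ and to $0$ outside $B(p,2s)$. Then $\db h_s$ is supported in the shell $S_s=\{s\le|z|\le2s\}$. For each large integer $m$, choose a set $Q_{s,m}\subset S_s$ of $O(m^{2n})$ points and smooth functions $g_q\ge0$, $q\in Q_{s,m}$, supported in $B(q,1/m)$, with $\sum g_q=1$ on $S_s$. We include the forms $g_q\,\db h_s$.
\end{itemize}

Let $\K$ be the inverse limit of the sets $\K_F$, over the finite subfamilies $F$. It is a compact convex set. For $T=(T_F)\in\K$ and a form $\Theta$ on some $Y_F$, we simply write $T(\Theta)$. The current $T_\emptyset$ lives on $X$. Put
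\[
\nu(T)=\inf_F\nu(T_F,o).
\]
The purpose of this section is to prove the following.

\begin{Th}\label{th-current}
Every $T\in\K$ satisfies $\nu(T)\le1/\rho(p)$.
\end{Th}

By Lemma \ref{lem-mono}, $\nu$ is a decreasing limit of affine upper semicontinuous functions, so it is itself affine and upper semicontinuous. By Bauer's maximum principle it attains its maximum at an extreme point, unless $\K$ is empty. Hence \emph{for the rest of this section we assume that $T$ is extreme and that $\nu(T)>0$.}

\begin{Lem}\label{lem-ergodic}
Let $\tau_j:Y_{F_j}\to[0,1]$ be Borel functions. Suppose that $T(\tau_j\,d\gamma)\to0$ for every smooth $1$-form $\gamma$ on every $Y_F$. Then there is $a\in[0,1]$ such that, along a subsequence, $T(\tau_j\Theta)\to aT(\Theta)$ for every continuous $2$-form $\Theta$ on every $Y_F$.
\end{Lem}

\begin{proof}
By a diagonal argument, a subsequence of the $\tau_jT$ converges on each $Y_F$. The limits form a compatible family $T'$. Both $T'$ and $T-T'$ are closed and positive, so both vanish on every $\sigma_l$, by \eqref{eq-nonneg}. Let $a=T'(\omega)$. If $a$ is $0$ or $1$, then one of the two families vanishes on a metric on each $Y_F$, and is zero. Otherwise $T'/a$ and $(T-T')/(1-a)$ lie in $\K$, and extremality gives $T'=aT$.
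\end{proof}

Whenever we can integrate by parts, we have
\begin{equation}\label{eq-CS}
|T(\tau\,d\gamma)|=|T(d\tau\wedge\gamma)|\le T(|d\tau|^2)^{1/2}\,T(|\gamma|^2)^{1/2}.
\end{equation}
The lemma then applies as soon as $T(|d\tau_j|^2)\to0$.

\begin{Lem}\label{lem-zero-one}
\begin{itemize}
\item[(a)] Each $T_F$ is carried by $E_F$.
\item[(b)] Let $Z\subset X$ be analytic. Then either $\one_ZT=0$ or $\one_ZT=T$.
\end{itemize}
\end{Lem}

\begin{proof}
Let $\chi:\mathbb{R}\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$.

(a) Put $\tau_j=\chi(-|w_l|/j)$. By Lemma \ref{lem-stokes}, $T(|d\tau_j|^2)=O(j^{-2})$. Thus $\one_{\{w_l\in\C^n\}}T$ is a multiple of $T$, hence is $0$ or $T$. It is not $0$, since $\nu(T)>0$.

(b) We may assume $Z\ne X$. Put $\tau_j=\chi(\psi_Z/j)$, with $\psi_Z$ as in Section \ref{sec-prelim1}(d). Let $f$ vanish near $-\infty$ and satisfy $f''=(\chi')^2$. Then $f(\psi_Z/j)$ is smooth on $X$, and
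\[
dd^cf(\psi_Z/j)\ge\tfrac1{4\pi}|d\tau_j|^2-O(1/j)\,\omega .
\]
So $T(|d\tau_j|^2)\to0$, and $\one_{X\setminus Z}T$ is a multiple of $T$.
\end{proof}

The next proposition is the central step. It moves the Lelong number away from $p$.

\begin{Prop}\label{prop-shell}
There is a constant $C_n$, depending only on $n$, such that each shell $S_s$ contains a point $x$ with $\nu(T)\le C_n\,\nu(T_\emptyset,x)$.
\end{Prop}

\begin{proof}
Fix $s$ and a radius $0<r\le s/4$. Cover $S_s$ by finitely many balls $B(e,r)$ with centers $e\in S_s$. We let $m\to\infty$ with these data fixed; the terms $O(1)$ below are independent of $m$. Divide $Q=Q_{s,m}$ into groups $Q_e\subset B(e,r)$.

Choose $q_0\in Q$, and let $F$ consist of the forms $g_q\db h_s$ with $q\ne q_0$. On $E_F$ define the additional function $w_{q_0}=h_s-\sum_{q\ne q_0}w_q$. Then
\begin{equation}\label{eq-partial}
\sum_{q\in Q}w_q=h_s,\qquad \db w_q=g_q\,\db h_s,\qquad \sum_{q\in Q}T(|\partial w_q|^2)\le T(|\db h_s|^2).
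\end{equation}
The inequality comes from Lemma \ref{lem-stokes}(b).

\smallskip\noindent\emph{Step 1: the test function.}
For $q\in Q$ put
\[
u_q=\log\frac{|w_q|^2}{m^2+|w_q|^2}+v_q,\qquad v_q=(2n+2)\big(\ell_{1/m}(z-q)-\ell_r(z-q)\big).
\]
Here $v_q$ is extended by $0$ outside $B(q,r)$. By \eqref{eq-ell} there are smooth forms $\theta^e\ge0$ on $X$, supported in $B(e,3r)$ and independent of $m$, such that
\[
dd^cv_q\ge-\theta^e\quad(q\in Q_e),\qquad T(\theta^e)\le C_n\,\nu(T_\emptyset,e,3r).
\]
Outside the closed ball $\bar B(q,1/m)$ the function $w_q$ is holomorphic. There we have
\begin{equation}\label{eq-uq}
dd^cu_q\ge-\theta^e-m^{-2}|\partial w_q|^2\qquad(q\in Q_e).
\end{equation}

We compare the $u_q$ with the constant $u_*=-(4n+3)\log m$.
\begin{itemize}
\item[(i)] Over $\bar B(q,1/m)$ we have $u_q\le v_q\le u_*-\log m+O(1)$.
\item[(ii)] Over $\{s/4\le|z|\le s/2\}$ all the $v_q$ vanish and $\sum w_q=z$. So some $|w_q|$ is at least $s/(4\,\#Q)$. Since $\#Q=O(m^{2n})$, we get $\max_qu_q\ge u_*+\log m-O(1)$.
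\end{itemize}

Let $u^e=\rmax(u_q:q\in Q_e)$, with $u^e=-\infty$ if $Q_e$ is empty, and let $\Lambda=(\log m)^{1/2}$. Over $B(p,s/2)$, define $u$ to be the $\Lambda$-gluing of the functions $u^e$. Over the complement of $\bar B(p,s/4)$, define it to be the $\Lambda$-gluing of the $u^e$ together with $u_*$. By (ii) the two definitions agree on the overlap when $m$ is large. Let $\tau_e$ be the weight of $u^e$.

Over $B(p,s/2)$ the $w_q$ vanish simultaneously only at $o$. Thus $u$ is smooth on $E_F\setminus\{o\}$, and it has a pole of weight $1$ at $o$. For fixed $m$, and outside a neighborhood of $o$, a function $u_q$ can contribute to $u$ only where $|w_q|$ is bounded away from $0$. Hence $du$, $dd^cu$ and $d\tau_e$ are bounded there.

\smallskip\noindent\emph{Step 2: the estimate.}
By (i), for large $m$ the function $u_q$ does not contribute to $u$ over $\bar B(q,1/m)$. So \eqref{eq-uq} holds wherever it is needed. Lemma \ref{lem-glue}(a) gives
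\[
dd^cu\ge-\sum_e\tau_e\theta^e-m^{-2}\sum_q|\partial w_q|^2+\kappa\Lambda\sum_e|d\tau_e|^2 .
\]
The constant $\kappa$ depends only on the number of centers $e$. By Lemma \ref{lem-stokes}(a) we may apply Lemma \ref{lem-pole}. Together with \eqref{eq-partial} it yields
\begin{equation}\label{eq-main}
\nu(T)+\kappa\Lambda\sum_eT(|d\tau_e|^2)\le\sum_eT(\tau_e\theta^e)+O(m^{-2}).
\end{equation}
Here $\tau_e$ and $d\tau_e$ are taken to be $0$ at $o$.

\smallskip\noindent\emph{Step 3: passing to the limit.}
The right side of \eqref{eq-main} is bounded and $\Lambda\to\infty$. Therefore $T(|d\tau_e|^2)\to0$.

The integration by parts in \eqref{eq-CS} is valid for $\tau_e$. At infinity this follows from Lemma \ref{lem-stokes}(a). At $o\in E_F$, use cut-off functions $\chi_t$ which vanish for $|y|\le t$ and equal $1$ for $|y|\ge2t$. Then $T(|d\chi_t|^2)$ stays bounded as $t\to0$, since $\nu(T_F,o,2t)$ does. On the other hand $T(\one_{\{0<|y|\le2t\}}|\gamma|^2)\to0$. So the error $T(\tau_e\,d\chi_t\wedge\gamma)$ tends to $0$.

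By Lemma \ref{lem-ergodic}, along a subsequence we have $\tau_eT\to a_eT$ for all $e$, where $\sum a_e\le1$. Now \eqref{eq-main} gives
\[
\nu(T)\le\sum_ea_eT(\theta^e)\le C_n\max_e\nu(T_\emptyset,e,3r).
\]
Finally let $r\to0$, and let $x\in S_s$ be a limit point of maximizing centers $e$. For fixed $r'$ and small $r$ we have $\nu(T_\emptyset,e,3r)\le\nu(T_\emptyset,e,r')$. Letting $e\to x$ and then $r'\to0$, we obtain $\nu(T)\le C_n\nu(T_\emptyset,x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-current}]
By Proposition \ref{prop-shell}, the set $\{x:\nu(T_\emptyset,x)\ge\nu(T)/C_n\}$ accumulates at $p$. By Siu's theorem it contains an irreducible compact curve $C$ through $p$, and $\one_CT_\emptyset=\mu[C]$ with $\mu>0$. Lemma \ref{lem-zero-one}(b) shows that $T$ is carried by the preimage of $C$. Hence
\[
T_\emptyset=\mu[C],\qquad \mu\int_C\omega=1 .
\]
It remains to show that $C$ is rational and that $\nu(T)\le\mu$.

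Let $Z$ consist of $p$ and the singular points of $C$. By Lemma \ref{lem-zero-one}(b), $T$ has no mass over $Z$. Almost every vector in the measure defining $T_F$ projects to a vector tangent to $C$. So we may regard $T_F$ as a positive current on $\tilde C\times(\C^n)^F$, where $\tilde C$ is the normalization and the twist is by the pulled-back forms. Its push-forward is $\mu[\tilde C]$, so it has finite mass. It is closed away from finitely many fibers. Points of $\tilde C$ have cut-off functions of arbitrarily small Dirichlet energy, so by \eqref{eq-CS} it is closed everywhere. Consequently Lemma \ref{lem-stokes}(a) and (b) hold on this space, with the same proof.

Fix $l$. By the Hodge decomposition on $\tilde C$, we can write $\alpha_l=\db f_l+\bar\zeta$, where $f_l$ is smooth and $\zeta=(\zeta_1,\dots,\zeta_n)$ is a vector of holomorphic $1$-forms. The function $G=w_l-f_l$ satisfies $\db G=\bar\zeta$. Lemma \ref{lem-stokes}(a), applied to $\sum_jG_j\zeta_j$, gives
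\[
0=T\Big(\sum_j dG_j\wedge\zeta_j\Big)=\mu\int_{\tilde C}\sum_j\bar\zeta_j\wedge\zeta_j .
\]
Thus $\zeta=0$, and every $\alpha_l$ is $\db$-exact on $\tilde C$. Any $(0,1)$-form with compact support in $C\setminus Z$ extends to a $(0,1)$-form on $X$ vanishing near $p$. By (I), such a form therefore pairs to zero with every holomorphic $1$-form on $\tilde C$. It follows that $\tilde C$ has genus $0$.

Now $G$ is holomorphic, so $T(|dG|^2)=0$ by Lemma \ref{lem-stokes}(b). Lemma \ref{lem-ergodic} then applies to the constant sequence $\tau=\chi\circ G$, for any smooth compactly supported $\chi:\C^n\to[0,1]$. It shows that $G$ is constant almost everywhere. After adding a constant to $f_l$, we conclude that $T_{\{l\}}$ is $\mu$ times the current of integration over the graph of $f_l$.

Choose a smooth map $f:\tilde C\to\C^n$ which is holomorphic near the preimage of $Z$, and which has distinct values and non-zero derivatives at the points over $p$. Extend $\db f$ to a form on $X$ vanishing on some $B(p,2^{-j})$. Approximate it by a form $\alpha_l$ from (I) vanishing on the same ball. Up to a constant, $f_l$ is then uniformly close to $f$, and both are holomorphic over that ball. So $f_l$ also has distinct values and non-zero derivatives at the points over $p$. Its graph therefore has multiplicity at most $1$ at $o$, and
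\[
\nu(T)\le\nu(T_{\{l\}},o)\le\mu\le1/\rho(p).\qedhere
\]
\end{proof}

\section{A taming form with a pole}

We can now prove the main result of Part 1.

\begin{Th}\label{th-model}
Let $0<c<\rho(p)$. There are numbers $0<\epsilon<1/3$ and $R>0$, and $\C^n$-valued $(0,1)$-forms $\alpha_1,\dots,\alpha_k$ vanishing near $p$, with the following property. For every sufficiently small $\lambda>0$, the twisted product $Y$ defined by $\lambda\alpha_1,\dots,\lambda\alpha_k$ carries a potential $\varphi=(u,\beta)$ such that:
\begin{itemize}
\item[(1)] $u$ is finite away from $o$ and has a pole of weight $c$ at $o$;
\item[(2)] $\varphi$ vanishes outside a compact subset of $X\times(\C^n)^k$;
\item[(3)] $(1-3\epsilon)\,\omega+R\sigma+D\varphi\ge0$.
\end{itemize}
\end{Th}

\begin{proof}
It suffices to prove the statement with $\epsilon=0$. Indeed, we may then apply it to a slightly larger $c$ and multiply by $1-3\epsilon$.

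The compact sets $\{T\in\K_F:\nu(T,o)\ge1/c\}$ form an inverse system, by Lemma \ref{lem-mono}. Its limit is empty, by Theorem \ref{th-current}. Hence one of these sets is empty. We fix such an $F$, which we may take to be non-empty, and number its elements $1,\dots,k$.

Let $\theta_r$ be as in \eqref{eq-theta}. We claim that, for some $R$ and $r$,
\[
T(\omega+R\sigma-c\,\theta_r)>0\quad\text{for all closed positive }T\ne0\text{ on }Y_F .
\]
Otherwise there are closed positive currents $T_j$ with
\[
T_j(\omega+\sigma)=1,\qquad T_j(\omega)+jT_j(\sigma)\le c\,\nu(T_j,o,2/j).
\]
Their masses are bounded, so we may assume that they converge to some $T$. By monotonicity in the radius, $\limsup\nu(T_j,o,2/j)\le\nu(T,o)$. In view of \eqref{eq-nonneg}, we get $T(\sigma)=0$ and $1=T(\omega)\le c\,\nu(T,o)$. This contradicts the choice of $F$.

By Sullivan's duality, $\omega+R\sigma-c\theta_r+d\beta_0$ is a metric for some $\beta_0$. Therefore the potential $\varphi_0=(u_0,\beta_0)$ with $u_0=c\psi_r$ satisfies (1) and
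\begin{equation}\label{eq-phi0}
\omega+R\sigma+D\varphi_0\ge g
\end{equation}
for some metric $g$. The dilation $w\mapsto\lambda w$ identifies $Y_F$ with $Y$, and changes $\sigma$ by an exact form. So a potential satisfying (1) and \eqref{eq-phi0} exists on $Y$ for every $\lambda>0$, with the same $R$. We still call it $\varphi_0$. By \eqref{eq-sigma}, the form $\omega+R\sigma$ is itself a metric on $Y$ when $\lambda$ is small.

It remains to arrange (2). Let $H=\sum_l\log(1+|w_l|^2)$. The derivatives of $H$ along translations extend smoothly to $(\P^n)^k$. Hence $dd^cH$ differs from $\sigma$ by the differential of a smooth $1$-form on $Y$, and so it is bounded. For small $t>0$, the potential $(u_0-tH,\beta_0)$ thus satisfies \eqref{eq-phi0} with $g/2$ in place of $g$. Its function tends to $-\infty$ at infinity.

Glue it to the constant potential $(-L,0)$, using Lemma \ref{lem-glue}(b). For $L$ large, the constant is inactive near the boundary of a small ball about $o$, and we delete it inside that ball. The resulting potential equals $(-L,0)$ near infinity. Adding $L$ gives $\varphi$.
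\end{proof}

\part{Balls in powers}

We now fix $p\in X$ and $0<c<\rho(p)$, together with $\epsilon$, $R$ and $\alpha_1,\dots,\alpha_k$ from Theorem \ref{th-model}. Let $K\subset X\setminus\{p\}$ be a compact set containing the supports of the $\alpha_l$.

\section{Preliminaries for Part 2}

Write points of $X^N$ as $x=(x_1,\dots,x_N)$, and let $P=(p,\dots,p)$. Let $\omega_j$ be the pull-back of $\omega$ from the $j$-th factor, let $\Omega=\sum\omega_j$, and let $J_0$ be the product complex structure.

Choose a function $\psi$ on $X$ which is smooth away from $p$ and equals $\log|z|^2$ on a small open ball $U\subset X\setminus K$ about $p$. Choose $B$ with $dd^c\psi\ge-B\omega$. The function $e^\psi$ is smooth on $X$. For $S\subset\{1,\dots,N\}$ put $\psi_S=\log\sum_{j\in S}e^{\psi(x_j)}$. The convexity of $\log\sum e^{t_j}$ gives
\begin{equation}\label{eq-psi}
dd^c\psi_S\ge-B\sum_{j\in S}\omega_j,\qquad dd^c\log(\eta^2+e^\psi)\ge-B\omega\quad(\eta>0).
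\end{equation}
We fix an integer $A\ge2$, and put $t=2R/A$, in such a way that
\begin{equation}\label{eq-A}
cB/A\le\epsilon,\qquad tB\le\epsilon/2 .
\end{equation}

Let $b=\lfloor N/k\rfloor$. Divide $I=\{1,\dots,kb\}$ into $b$ \emph{blocks} of $k$ elements each. We write a block as $a=(a_1,\dots,a_k)$.

\begin{Lem}\label{lem-design}
For all large $N$ there are sets $\A_1,\dots,\A_N$, each consisting of $A$ blocks, such that any two of them have at most one block in common.
\end{Lem}

\begin{proof}
A random set of $A$ blocks shares at least two blocks with a given one with probability at most $A^4/b^2$. For large $N$ we have $NA^4/b^2<1$, so the sets can be chosen one after another.
\end{proof}

From now on we fix such an $N$ and such sets. If $a\in\A_i$, we say that $i$ \emph{uses} the block $a$.

\section{Sharing the twisted coordinates}

Let $\tilde Y=X^N\times(\P^n)^I$ be the twisted product over $X^N$ defined by
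\[
\db w_j=\tilde\alpha_j,\qquad\text{where}\quad\tilde\alpha_{a_l}=\lambda\sum_{i\text{ uses }a}\mathrm{pr}_i^*\alpha_l .
\]
Denote its almost complex structure by $\tilde J$, and fix a metric $g$ on it. By \eqref{eq-sigma}, if $\lambda$ is small enough then there is $\delta>0$ such that
\begin{equation}\label{eq-rest}
\epsilon\,\Omega+\sum_{j\in I}t_j\sigma_j\ge\delta g\qquad\text{whenever }t/2\le t_j\le t .
\end{equation}
We fix such a $\lambda$, small enough also for Theorem \ref{th-model}. Let $\varphi=(u,\beta)$ be the potential on $Y$ given by that theorem. Put
\[
\Theta=(1-\epsilon)\,\Omega+t\sum_{j\in I}\sigma_j .
\]

\begin{Prop}\label{prop-share}
There is a potential $\tilde\varphi=(\tilde u,\tilde\beta)$ on $\tilde Y$ such that:
\begin{itemize}
\item[(1)] $\tilde u$ is finite where $x\ne P$, and has a pole of weight $c$ at $(P,0)$;
\item[(2)] there is $W$ such that, for each $j\in I$, on the set $\{|w_j|>W\}$ (including the hyperplane at infinity) $\tilde\varphi$ is pulled back by the projection which forgets $w_j$;
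\item[(3)] $\Theta+D\tilde\varphi\ge\frac\delta2g$.
\end{itemize}
\end{Prop}

\begin{proof}
For $a\in\A_i$, let $S(i,a)$ be the set of users of $a$ other than $i$. By Lemma \ref{lem-design}, for fixed $i$ the sets $S(i,a)$ are pairwise disjoint. Let $\varphi_{i,a}$ be the pull-back of $\varphi$ by the map
\[
\pi_{i,a}:\tilde Y\to Y,\qquad (x,w)\mapsto(x_i,w_{a_1},\dots,w_{a_k}).
\]
This map is holomorphic on the open set where $x_j\notin K$ for all $j\in S(i,a)$. Outside that set we need a substitute for $\varphi_{i,a}$. So for each $i$ and each subset $\B\subset\A_i$ we define
\[
(u^{i,\B},\beta^{i,\B})=\frac1A\sum_{a\in\A_i\setminus\B}\varphi_{i,a}+\frac1A\sum_{a\in\B}\big(c\,\psi_{S(i,a)}+L,\ 0\big).
\]
The forms $\beta^{i,\B}$ do not depend on the constant $L$. Hence we can first choose $\Lambda$ as in Lemma \ref{lem-glue}(b), for these forms and for $\delta$. We then choose $L$ so that
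\[
c\min_K\psi+L-\max_Yu>2A\Lambda .
\]
Let $\tilde\varphi$ be the $\Lambda$-gluing of all these potentials.

Each $u^{i,\B}$ has a pole of weight $c$ at $(P,0)$, and $u^{i,\emptyset}$ is finite where $x_i\ne p$. This proves (1). Property (2) follows from Theorem \ref{th-model}(2).

To prove (3), suppose that $(i,\B)$ is active at a point, and let $a\in\A_i\setminus\B$. If $x_j\in K$ for some $j\in S(i,a)$, then the choice of $L$ gives $u^{i,\B\cup\{a\}}>u^{i,\B}+2\Lambda$, a contradiction. So $\pi_{i,a}$ is holomorphic near the point, and Theorem \ref{th-model}(3) gives
\[
D\varphi_{i,a}\ge-(1-3\epsilon)\,\omega_i-R\sum_{j\in a}\sigma_j .
\]
The sets $S(i,a)$ are disjoint. So, by \eqref{eq-psi} and \eqref{eq-A}, the terms with $a\in\B$ contribute at least $-\epsilon\sum_{j\ne i}\omega_j$ in total. Adding up, we find
\[
\Theta+D(u^{i,\B},\beta^{i,\B})\ge\epsilon\,\Omega+\sum_{j\in I}t_j\sigma_j ,
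\]
where $t_j=t-R/A=t/2$ if $j$ lies in a block of $\A_i\setminus\B$, and $t_j=t$ otherwise. By \eqref{eq-rest}, Lemma \ref{lem-glue}(b) applies.
\end{proof}

\section{From the twisted product to the power}\label{sec-transfer}

Each projective space in $\tilde Y$ now has the small size $t$. We shall replace the $j$-th one by a magnified neighborhood of $p$ in the $j$-th factor of $X^N$.

\begin{proof}[Proof of Theorem A]
Given $c<\rho(X)$, choose $p$ with $c<\rho(p)$, and keep the notation above. Let $\eta>0$ be a small parameter. All implied constants are independent of $\eta$.

\smallskip\noindent\emph{The almost complex structure.}
Let $\chi$ be a cut-off function on $X$, supported in $U$ and equal to $1$ near $p$. Put $J_\eta=J_0+\mathcal E$. Here the $j$-th component of $\mathcal Ev$ is $0$ for $j\notin I$, and in the coordinates $z$ it is
\[
(\mathcal Ev)_j=-2i\,\eta\,\chi(x_j)\,\tilde\alpha_j(v)\qquad(j\in I).
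\]
The endomorphism $\mathcal E$ anticommutes with $J_0$. It depends only on the components $v_i$ with $x_i\in K$, and takes values in the components with $x_j\in U$. Since $K\cap U=\emptyset$, we have $\mathcal E^2=0$. Thus $J_\eta$ is an almost complex structure. It is tamed by $\Omega$ for small $\eta$, and it equals $J_0$ on the neighborhood $O=(X\setminus K)^N$ of $P$.

\smallskip\noindent\emph{The potential.}
Given $x^0\in X^N$, let $I_0=\{j\in I:x^0_j\in U\}$. Near $x^0$, define a map $\Phi(x)=(x,w)$ to $\tilde Y$ as follows. For $j\in I_0$ put $w_j=z(x_j)/\eta$. For the other $j\in I$, let $w_j$ be a fixed point at infinity.

When $\eta$ is small we have $|z|/\eta>W$ near $\partial U$. By Proposition \ref{prop-share}(2), the function $u_\eta=\tilde u\circ\Phi$ and the $1$-form $\gamma=\Phi^*(d^c\tilde u+\tilde\beta)$ therefore do not depend on $x^0$. They are smooth on $X^N\setminus\{P\}$, and $u_\eta$ has a pole of weight $c$ at $P$. Define a potential $(u_\eta,\beta_\eta)$ on $(X^N,J_\eta)$ by
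\[
d^cu_\eta+\beta_\eta=\gamma+t\sum_{j\in I}d^c_{J_0}\log\big(\eta^2+e^{\psi(x_j)}\big).
\]
The form $\beta_\eta$ is bounded, because $\Phi$ is holomorphic on $O$.

For $j\in I_0$ we have $dd^c_{J_0}\log(\eta^2+e^{\psi(x_j)})=\Phi^*\sigma_j$. Hence at $x^0$,
\begin{equation}\label{eq-final}
\Omega+D(u_\eta,\beta_\eta)=\Phi^*(\Theta+D\tilde\varphi)+\Big[\epsilon\,\Omega+t\sum_{j\in I\setminus I_0}dd^c_{J_0}\log\big(\eta^2+e^{\psi(x_j)}\big)\Big].
\end{equation}

\smallskip\noindent\emph{Positivity.}
By \eqref{eq-psi} and \eqref{eq-A}, the bracket is at least $\frac\epsilon2\Omega$ with respect to $J_0$. It is bounded independently of $\eta$, since $e^\psi$ is bounded below outside $U$. As $J_\eta-J_0=O(\eta)$, the bracket is at least $\frac\epsilon4\Omega$ with respect to $J_\eta$ for small $\eta$.

We claim that the first term on the right of \eqref{eq-final} is non-negative. On $O\setminus\{P\}$ this is clear, since $\Phi$ is holomorphic there. In general, consider the vector
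\[
d\Phi(J_\eta v)-\tilde J\,d\Phi(v).
\]
Its component along $X^N$ is $\mathcal Ev$, which has size $O(\eta)|v|$. Its components with $j\in I\setminus I_0$ vanish, since translations fix the points at infinity. For $j\in I_0$ its component is the translation vector $2i(1-\chi(x_j))\tilde\alpha_j(v)$. This is non-zero only where $|w_j|\ge\mathrm{const}/\eta$, and there its Fubini--Study length is $O(\eta)|v|$.

The form $\Theta+D\tilde\varphi$ does not depend on $\eta$. It is smooth, hence bounded, over the compact set $X^N\setminus O$. At points of that set, Proposition \ref{prop-share}(3) therefore gives a constant $\delta'>0$ with
\[
\Phi^*(\Theta+D\tilde\varphi)(v,J_\eta v)\ge\delta'\,|d\Phi(v)|^2-O(\eta)\,|d\Phi(v)|\,|v| .
\]
Lengths here are taken in the product K\"ahler metrics, so $|d\Phi(v)|\ge|v|$. The claim follows for small $\eta$.

We have shown that $\Omega+D(u_\eta,\beta_\eta)\ge\frac\epsilon4\Omega$. By Proposition \ref{prop-ball}, $w_G(X^N)\ge c$. The only condition on $N$ was that of Lemma \ref{lem-design}.
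\end{proof}

\section{The projective case}\label{sec-proj}

We recall some facts from \cite[Chapter II]{Ko}. On a smooth projective variety, every rational curve through a very general point belongs to a family that covers the variety. A covering family is \emph{minimal} if its members through a general point form a complete family. The members of such a family are called \emph{minimal curves}. The following upper bound combines Gromov's argument with the non-vanishing of Gromov--Witten invariants proved by Koll\'ar and Ruan.

\begin{Th}[{\cite[Theorem 1.1]{BCF}}]\label{th-upper}
Let $M$ be a smooth projective variety with a K\"ahler form $\omega$, and let $C\subset M$ be a minimal curve. Then $w_G(M)\le\int_C\omega$.
\end{Th}

\begin{proof}[Proof of Theorem B]
Let $p$ be very general. If $X$ is not uniruled, no rational curve passes through $p$. Then $\rho(X)=\infty$, and (1) follows from Theorem A.

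Suppose that $X$ is uniruled. A rational curve of least area through $p$ lies in a covering family. By specialization, every point of $X$ lies on a rational curve of no larger area. Hence $\rho(X)=\rho(p)<\infty$. The least area of a rational curve through a very general point of $X^N$ is also $\rho(X)$, as one sees by projecting to the factors. A curve of this area is minimal, because a reducible or non-reduced degeneration of it would have a component of smaller area through the point. Theorem \ref{th-upper} gives $w_G(X^N)\le\rho(X)$ for all $N$. With Theorem A this proves (1) and (2).

If $[\omega]$ is integral, every curve has positive integral area. This gives (3).
\end{proof}

\section{Examples}

\subsection{Calabi--Yau varieties and varieties of general type}
A variety of non-negative Kodaira dimension is not uniruled, so $w_G(X^N)\to\infty$ for every K\"ahler form on it. Suppose that $[\omega]=c_1(\lb)$. Through each point of $X^N$ there passes a copy of $X$. So the Seshadri constants of $\lb^{\boxtimes N}$ are at most $(\lb^n)^{1/n}$, for all $N$. The balls of Theorem A therefore cannot be obtained by the methods of Example \ref{ex-NO}. If $X$ is simply connected, the mechanism of Example \ref{ex-flux} is not available either.

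\subsection{Fano varieties}
Let $X$ be Fano, with $[\omega]=c_1(X)$. Then $\rho(X)$ is the least anticanonical degree of a free rational curve. It is an integer between $2$ and $n+1$ \cite{Ko}. So Biran's conjecture holds for all high powers of every Fano variety with this form. For a smooth cubic surface, volume gives $w_G(X)\le\sqrt3$. The surface is covered by conics, so $w_G(X^N)\to2$.

\subsection{Toric varieties}
Let $X$ be a smooth projective toric variety with moment polytope $\Delta$, and let $h_\Delta$ be the support function of $\Delta$. The \emph{lattice width} of $\Delta$ is the minimum of $h_\Delta(v)+h_\Delta(-v)$ over non-zero cocharacters $v$.

A curve meeting the open orbit has area $\sum h_\Delta(v_i)$. Here the $v_i$ are the non-zero cocharacters given by its branches at the boundary, and $\sum v_i=0$. By subadditivity this area is at least $h_\Delta(v_1)+h_\Delta(-v_1)$, with equality for the closure of a one-parameter subgroup. Thus $\rho(X)$ is the lattice width of $\Delta$.

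The lattice width was conjectured to be an upper bound for $w_G(X)$ in \cite{AHN}, and this was proved in \cite{BCF}. Theorem B shows that it is exactly the limit of the widths $w_G(X^N)$.

\end{document}
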